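\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}

\newcommand{\T}{\mathbb{T}^2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\srb}{\mu_{\mathrm{SRB}}}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}\ }

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Convergence of Ulam's method for smooth Anosov diffeomorphisms of the two-torus}
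\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ulam's method replaces a chaotic map by a Markov chain on the cells of a grid and uses the stationary law of the chain to estimate the physical measure.
For Anosov maps, convergence has been established with Markov partitions or after additional smoothing, but the method is normally run on a square grid with neither.
We prove that for every $C^\infty$ Anosov diffeomorphism of the two-torus the unmodified method on the $N\times N$ grid converges to the SRB measure as $N\to\infty$ through a set of density one.
No grid sizes need be discarded if the map is $C^1$-close to an area-preserving Anosov diffeomorphism, or if its SRB measure is not its measure of maximal entropy.
The proof verifies Pesin's entropy formula in the limit, by showing that the discretisation errors carry almost no information about the phase between the scale of the grid and the scale of the symbolic dynamics.
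\end{abstract}

\maketitle

\section{Introduction}

Ulam \cite{Ulam} proposed computing invariant measures by recording how a map redistributes volume among small cells.
Let $T$ be a diffeomorphism of $\T=\R^2/\Z^2$, and partition $\T$ into the $N^2$ standard squares of side $1/N$.
The \emph{Ulam matrix} of $T$ is the stochastic matrix
\[
  K_T(Q,Q')=\frac{\Leb(Q\cap T^{-1}Q')}{\Leb(Q)},
\]
indexed by these cells.
Choose any stationary probability vector of $K_T$, and let $\mu_N$ be the measure that distributes the mass of each cell uniformly over that cell.
One would like $\mu_N$ to converge to the physical measure of $T$.

For piecewise expanding maps there is a well-developed theory.
Convergence was proved on the interval by Li \cite{Li} and by Blank and Keller \cite{BK}, and for strongly expanding multidimensional maps by Ding and Zhou \cite{DZ}.
The basic tool is a Lasota--Yorke inequality that is uniform in the grid, which also gives stability of the isolated spectrum \cite{KL}.

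For Anosov diffeomorphisms the physical measure is the Sinai--Ruelle--Bowen measure $\srb$, which is usually singular.
Froyland \cite{F95} obtained convergence in dimension two with Markov partitions in place of the grid.
Dellnitz and Junge \cite{DJ} and Blank, Keller and Liverani \cite{BKL} keep the grid, but add noise on a much larger scale than the cells.
It is shown in \cite{BKL} that without this noise the Ulam matrix can have large spurious eigenvalues, even for linear maps, and the question of whether the SRB measure is nevertheless stable is left open there.
Our first main result answers it for every smooth Anosov diffeomorphism of $\T$, up to a negligible set of grid sizes.

\begin{mainthm}\label{thmA}
Let $T$ be any $C^\infty$ Anosov diffeomorphism of $\T$.
Then $\mu_N\to\srb$ weakly as $N\to\infty$ through a set of integers of density one.
Likewise, $\mu_{2^j}\to\srb$ as $j\to\infty$ through a set of density one.
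\end{mainthm}

Our second main result gives two conditions under which the whole sequence converges.

\begin{mainthm}\label{thmB}
There is a $C^1$-open set $\mathcal U$, containing every $C^\infty$ Anosov diffeomorphism of $\T$ that preserves a smooth area, with the following property.
If $T$ is a $C^\infty$ Anosov diffeomorphism of $\T$ and either
\begin{enumerate}
\item $T\in\mathcal U$, or
\item $\srb$ is not the measure of maximal entropy of $T$,
\end{enumerate}
then $\mu_N\to\srb$ weakly as $N\to\infty$.
\end{mainthm}

Condition (1) covers every smooth, $C^1$-small perturbation of the cat map.
By Liv\v{s}ic's theorem, condition (2) says exactly that two periodic orbits have different unstable Lyapunov exponents.
For maps satisfying neither condition we obtain only Theorem \ref{thmA}, and we do not know whether exceptional grid sizes really occur.
We obtain no rate of convergence.

The Ulam chain is a small random perturbation of $T$, but its noise depends on the position of a point within its cell.
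After rescaling, the noise does not vary continuously with the base point, as is assumed in Kifer's theory of stochastic stability \cite{Kifer}.
The Fourier schemes of Crimmins and Froyland \cite{CF} avoid this difficulty by using a different discretisation.
We keep the grid and work with entropy.

The dynamics magnifies a displacement of size $1/N$ to unit size in about $\log N$ steps.
The magnification overshoots $N$ by a bounded factor $2^\tau$, and we call $\tau$ the \emph{phase}.
Run two copies of the chain from the same cell.
Their separation on the grid reveals almost nothing about $\tau$.
However, this separation and the later itineraries of the two copies together determine $\tau$.
So if $\tau$ is well spread then the itineraries have large entropy, and Pesin's formula follows.
The phase can be spread by varying $N$, which leads to Theorem \ref{thmA}.
It is also spread by the nonlinearity of the unstable or the stable Jacobian, which leads to Theorem \ref{thmB}.

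The use of a slope that is nearly independent of symbolic data comes from Wu's proof \cite{Wu} of Furstenberg's intersection conjecture, and our entropy count is closest to Austin's version \cite{Austin} of that proof.
To spread the phase we adapt Hochman's treatment of repeated convolutions by the Berry--Esseen theorem \cite{Hochman}.
We study temporal distance functions modulo polynomials, an idea of Tsujii \cite{Tsujii} and of Tsujii and Zhang \cite{TZ}.

Section \ref{sec:chain} collects background and the basic properties of the Ulam chain.
Section \ref{sec:phase} defines the phase and shows that it is spread (Proposition \ref{prop:random} and Theorem \ref{thm:spread}).
Section \ref{sec:entropy} turns this into the entropy formula (Theorem \ref{thm:entropy}), and Section \ref{sec:conv} deduces Theorems \ref{thmA} and \ref{thmB}.
A geometric lemma is proved in Appendix \ref{app}.

\section{The Ulam chain}\label{sec:chain}

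Throughout, $T$ is a $C^\infty$ Anosov diffeomorphism of $\T$.
Logarithms are to base $2$, and $H$ and $I$ denote Shannon entropy and mutual information.
The constants $c,C>0$ may change from line to line but never depend on $N$.
The parameter $N$ is always chosen last and is taken as large as necessary.

\subsection{Anosov diffeomorphisms of the two-torus}

Put
\[
  \varphi^u=\log\|DT|_{E^u}\|,\qquad \varphi^s=-\log\|DT|_{E^s}\|,\qquad \psi=\log|\det DT|.
\]
Then $\psi$ is cohomologous to $\varphi^u-\varphi^s$.
We call a function \emph{trivial} if it is cohomologous to a constant.
We use the following standard facts \cite{Bowen,KH}, together with shadowing and bounded distortion.
\begin{enumerate}[label=(H\arabic*)]
\item $T$ is topologically conjugate to a hyperbolic automorphism.
The line fields $E^u,E^s$ are orientable and $C^1$, and their leaves are uniformly $C^\infty$.
\item There are Markov partitions of arbitrarily small diameter whose rectangles are topological discs, bounded by arcs of the stable and unstable manifolds of a fixed point.
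We write $(\Sigma,\sigma)$ for the associated mixing subshift.
The coding is boundedly finite-to-one.
\item\label{H3} $\srb$ is the only invariant probability measure $\mu$ with $h(\mu)\ge\int\varphi^u\,d\mu$.
It is the Gibbs measure of $-\varphi^u$, which has pressure zero, and it mixes H\"older observables exponentially fast.
It is the measure of maximal entropy if and only if $\varphi^u$ is trivial.
\item\label{H4} Let $X$ be a unit vector field spanning $E^u$, and write $DT\,X=J\cdot X\circ T$.
Parametrise $W^u(x)$ by $\gamma_x:\R\to\T$, with $\gamma_x(0)=x$, using arclength weighted at $y$ by $\prod_{j\ge1}J(T^{-j}x)/J(T^{-j}y)$.
Then $T\gamma_x(t)=\gamma_{Tx}(J(x)t)$, and two such parametrisations of one leaf differ by an affine map.
For bounded $t$, the map $\gamma_x(t)$ is uniformly smooth in $t$ and H\"older in $x$.
\end{enumerate}
We fix a Markov partition that is fine enough for Lemma \ref{lem:geom} below.

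\subsection{Steering the chain}

Let $(Q_i)_{i\in\Z}$ be the stationary Markov chain with matrix $K_T$ and with the stationary vector that defines $\mu_N$.
It is shadowed by a unique orbit $Y_i=T^iY_0$ with $\dist(Y_i,Q_i)\le C/N$.
The law of $Y_0$ is $T$-invariant and has the same weak limit points as $\mu_N$.
The next lemma says that the chain follows true orbits with a definite probability.

\begin{lemma}\label{lem:follow}
Let $S=T$ or $T^{-1}$, and let $E$ be a subset of a cell $Q$ of relative area at least $\eta$.
For each $k$ there is $x\in E$ such that the $K_S$-chain started at $Q$ visits the cells of $Sx,\dots,S^kx$ in turn with probability at least $(\eta C^{-k})^k$.
Here $C$ depends only on $\sup\|DS^{\pm1}\|$.
\end{lemma}

\begin{proof}
The points of $Q$ have at most $C^k$ cell itineraries of length $k$.
One of these is therefore shared by a set $E'\subseteq E$ of relative area at least $\eta C^{-k}$.
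Each transition of this itinerary has probability at least $\Leb(S^iE')/\Leb(Q)\ge\eta C^{-2k}$.
\end{proof}

The cells $(Q_i)_{i\le t}$ determine the local unstable leaf of $Y_t$.
Let $I_t$ be the projection of $Q_t$ to this leaf along stable leaves, an arc of length comparable to $1/N$.
For every $\eta>0$ there are $k$ and $c>0$ with the following property.
\begin{itemize}
\item[($*$)] Given $(Q_i)_{i\le t}$ and an arc $I'\subseteq I_t$ with $|I'|\ge\eta|I_t|$, some value of $(Q_{t+1},\dots,Q_{t+k})$ has conditional probability at least $c$ and forces $Y_t\in I'$.
\end{itemize}
Indeed, apply Lemma \ref{lem:follow} to the points of $Q_t$ that project to the middle half of $I'$.
Following such a point for $k$ steps places $Y_t$ within $C2^{-ck}/N$ of its projection.

Repeated use of ($*$) shows that $Y_0$ is almost surely not a fixed point.
By invariance, it almost surely avoids the boundary of the Markov partition.
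Hence the orbit $(Y_i)$ has a well-defined itinerary $a=(a_i)\in\Sigma$.

Let $\theta$ be the shift on the sample space of the chain.
A random time $n$ is \emph{regular} if $i\mapsto i+n\circ\theta^i$ is at most $C$-to-one.
For such a time and any event $E$, stationarity gives
\begin{equation}\label{eq:transport}
  \PP(\theta^{n}\omega\in E)=\E\big[\mathbf 1_E\cdot\#\{j:n\circ\theta^{-j}=j\}\big]\le C\,\PP(E).
\end{equation}

\begin{lemma}\label{lem:nonnull}
Let $q$ be a regular stopping time for the filtration generated by $(a_i)$.
Let $\mathcal F$ be any sub-$\sigma$-algebra of the past at time $q$ for which $a_q$ is measurable.
For all $b\ge1$ and $\epsilon>0$ there is $c>0$ such that, for large $N$,
\[
  \PP\Big(\min_w\PP(a_{q+1}\dots a_{q+b}=w\mid\mathcal F)<c\Big)\le\epsilon,
\]
where $w$ ranges over the words of length $b$ that may follow $a_q$.
The constant $c$ depends on $q$ and $\mathcal F$ only through the regularity constant of $q$.
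\end{lemma}

\begin{proof}
First let $q=0$ and $\mathcal F=\sigma(a_i:i\le0)$.
For $t<0$ let $U_t$ be the image under $T^t$ of the unstable arc that crosses the rectangle $a_0$ through $Y_0$.
It is $\mathcal F$-measurable and contains $Y_t$.
Let $s$ be the largest $t$ for which the unstable expansion between times $t$ and $0$ is at least $C_*N$.
This is a regular time.
If $C_*$ is large, then for each $K$ there is $\eta>0$ such that $\eta|I_t|\le|U_t|\le|I_t|/4$ whenever $s-K\le t\le s$.

Let $G_t$ be the event that $U_t\subseteq I_t$ and $|U_t|\ge\eta|I_t|$.
By ($*$) and \eqref{eq:transport}, outside an event of probability $C2^{-cK}$ there is $t\in[s-K,s]$ for which $Y_t$ lies in the middle half of $I_t$.
Then $G_t$ occurs.
So, given $\epsilon'>0$, we may fix $K$ such that $\PP(\bigcup_tG_t)\ge1-\epsilon'$.
At most $C_K$ of the events $G_t$ occur together.

The event $G_t$ is determined by $(Q_i)_{i\le t}$ and $\mathcal F$.
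On $G_t$, an admissible word $w$ corresponds to a subarc of $I_t$ of definite relative length.
By ($*$), its probability given $(Q_i)_{i\le t}$ and $\mathcal F$ is at least some $c'>0$.
Hence every $E\in\mathcal F$ on which $w$ is admissible satisfies
\[
  C_K\,\PP(E,\ a_1\dots a_b=w)\ge c'\sum_t\PP(E\cap G_t)\ge c'(\PP(E)-\epsilon').
\]
Take for $E$ the event that $w$ is admissible and $\PP(a_1\dots a_b=w\mid\mathcal F)<c'/2C_K$.
Then $\PP(E)\le2\epsilon'$, and summing over $w$ proves this case.

For a general $q$, with $\mathcal F$ the whole past, apply \eqref{eq:transport}.
By Markov's inequality, passing to a smaller $\sigma$-algebra replaces $(c,\epsilon)$ by $(c/2,2\epsilon)$.
\end{proof}

\section{Spreading of the phase}\label{sec:phase}

Let $\varphi$ be $\varphi^u$ or $\varphi^s$.
By Sinai's lemma \cite{Bowen} and averaging along orbits, there are a positive H\"older function $\varphi^-$ of left-infinite words and a H\"older function $g$ on $\Sigma$ such that
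\begin{equation}\label{eq:sinai}
  \sum_{p\le i<q}\varphi(Y_i)=R(p,q)+g(\sigma^qa)-g(\sigma^pa),
  \qquad R(p,q)=\sum_{p<i\le q}\varphi^-(\dots a_{i-1}a_i).
\end{equation}
If $\varphi$ is trivial we take $\varphi^-$ to be constant.
We define two clocks:
\begin{align*}
  &\text{the \emph{forward clock}:} && \varphi=\varphi^u, && p_i=i, && q_i=\min\{q:R(i,q)\ge\log N\};\\
  &\text{the \emph{backward clock}:} && \varphi=\varphi^s, && q_i=i, && p_i=\max\{p:R(p,i)\ge\log N\}.
\end{align*}
In both cases $p_i$ and $q_i$ are nondecreasing regular times with bounded increments.
Moreover $q_0$ is a stopping time, and $p_0$ is known at time $q_0$.
The \emph{phase} is the bounded stationary process $\tau_i=R(p_i,q_i)-\log N$.
It satisfies
\begin{equation}\label{eq:increment}
  \tau_j-\tau_i=R(q_i,q_j)-R(p_i,p_j)\qquad(i<j).
\end{equation}

A \emph{labelling} is a process $o_i=o_0\circ\theta^i$ with values in a finite alphabet that does not depend on $N$.
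Given a labelling, let $x_i$ consist of $o_i$ and the two words $(a_j)_{p_{i-1}<j\le p_i}$ and $(a_j)_{q_{i-1}<j\le q_i}$.
Thus a block of the finite-valued process $(x_i)$ records the itinerary near $p_0$ and near $q_0$.

We allow $N$ to be random.
This means that $N$ is drawn first, from a finitely supported law, and the corresponding stationary chain is then run.
A \emph{sequence of grids} is a sequence of such laws whose supports tend to infinity, and limits in $N$ are taken along it.

\begin{definition}
A clock is \emph{spread} along a sequence of grids if, for every labelling and every $C_1>0$,
\[
  \limsup_N H\big(\lfloor2^L\tau_0\rfloor\;\big|\;x_{[-C_1L,C_1L]}\big)\ge L-o(L)\qquad\text{as }L\to\infty.
\]
\end{definition}

\subsection{Spreading by the grid size}

\begin{proposition}\label{prop:random}
Suppose that $\varphi^u$ is cohomologous to a constant $\kappa$.
If along a sequence of grids the law of $\log N\bmod\kappa$ converges to a law with bounded density, then the forward clock is spread.
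\end{proposition}

\begin{proof}
Here $\tau_i=\tau=-\log N\bmod\kappa$ does not depend on $i$.
Pass to a subsequence along which $((x_i),\tau)$ converges in law.
The limit law of $\tau$ has no atoms, so the conditional entropies converge, and we may work with the limit process.
For it, $H(\lfloor2^L\tau\rfloor)\ge L-C$.
The process $(x_i)$ is stationary given $\tau$, and the entropy rate of a mixture is the mean of the entropy rates \cite[Theorem 8.4]{Walters}.
Hence $I(\tau;x_{[-n,n]})=o(n)$, which proves the claim.
\end{proof}

\subsection{Spreading by nonlinearity}

\begin{theorem}\label{thm:spread}
If the function $\varphi$ defining a clock is not trivial, then the clock is spread along every sequence of integers $N\to\infty$.
\end{theorem}

Nontriviality enters through the following construction.
Let $\Gamma\ne\Gamma'$ be unstable arcs crossing the same Markov rectangle, and let $z\mapsto z'$ be the stable holonomy from $\Gamma$ to $\Gamma'$.
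The \emph{temporal distance} is the function on $\Gamma$ defined, up to an additive constant, by
\begin{equation}\label{eq:delta}
  \Delta(z)-\Delta(z_0)=\sum_{j\in\Z}\big[\varphi(T^jz')-\varphi(T^jz)-\varphi(T^jz_0')+\varphi(T^jz_0)\big].
\end{equation}
It is uniformly H\"older, and it does not change when a H\"older coboundary is added to $\varphi$.
For a word $u=u_1\dots u_r$ that begins with the given rectangle, let $\Gamma_u\subseteq\Gamma$ be the corresponding subarc, and put $\omega(u)=\osc_{\Gamma_u}\Delta$.
The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:geom}
Suppose that $\varphi\in\{\varphi^u,\varphi^s\}$ is not trivial and that the Markov partition is fine enough.
There are $b\ge1$ and $c,C>0$ such that, for all $\Gamma$, $\Gamma'$ and $u$:
\begin{enumerate}
\item $\omega(u_1)\ge c\dist(\Gamma,\Gamma')$ and $\omega(u)\le C2^{-c|u|}$;
\item $\omega(ue)\ge c\,\omega(u)$ for every letter $e$ that may follow $u$;
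\item there are admissible words $w,w'$ of length $b$ such that the values of $\Delta$ on $\Gamma_{uw}$ differ from those on $\Gamma_{uw'}$ by at least $\omega(u)/2$.
\end{enumerate}
\end{lemma}

The plan for Theorem \ref{thm:spread} is as follows.
We first find a window so long that doubling it reveals little more about the phase.
Resampling the past then translates the phase by a temporal distance without increasing its entropy.
After many such translations the phase has been shifted by a sum of nearly independent terms, and this sum has almost full entropy at almost every scale.

\subsubsection{Proof of Theorem \ref{thm:spread}}

Fix a labelling and $C_1$, and pass to a subsequence along which the law of $(x_i)$ converges.
Let $\epsilon>0$ be small.
We shall choose a large integer $M$, then a small $\delta>0$, then $L$, and finally $N$.
Write $[t]=\lfloor2^Lt\rfloor$.

\step{Step 1: Choice of the window.}
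Let $d=C_0L$, where $C_0$ is so large that, for large $L$, letters more than $d/2$ places back affect sums of $\varphi^-$ by at most $2^{-L}$, and $\omega(u)\le2^{-L}$ whenever $|u|\ge d/2$.
Let $n_0>C_1L$ be a fixed multiple of $L$ such that any $n_0$ consecutive $x_i$ contain at least $d$ letters on the $p$-side and at least $d$ letters on the $q$-side.
Put
\[
  F(n)=H([\tau_0]\mid x_{(-n,0]}).
\]
By \eqref{eq:increment} and stationarity,
\begin{equation}\label{eq:window}
  H([\tau_0]\mid x_{(j-n,j]})=F(n)+O(1)\qquad\text{for }0\le j\le n-n_0.
\end{equation}
The function $F$ is nonincreasing, and $0\le F\le L+O(1)$.
So there is $n=2^in_0$, with $1\le i\le 2/\delta+1$, such that $F(n)-F(2n)\le\delta L$.
By \eqref{eq:window}, it suffices to prove that $F(n)\ge(1-C\epsilon)L$.

Set
\[
  A=x_{(-n,0]},\qquad B=x_{(0,n]},\qquad \xi=[\tau_0],\qquad \zeta=[\tau_n].
\]
The choice of $n$ and \eqref{eq:window} give the first two of the bounds
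\begin{equation}\label{eq:info}
  I(\zeta;A\mid B)\le\delta L,\qquad I(\xi;B\mid A)\le\delta L+O(1),\qquad I(A;B)\le\delta L.
\end{equation}
The third holds for large $L$ and $N$, because adjacent $n$-blocks of the limiting stationary process have mutual information $o(n)$, while $n/L$ is bounded in terms of $\delta$.

\step{Step 2: Resampling the past.}
Let $(A',\xi')$ be a conditionally independent copy of $(A,\xi)$ given $(B,\zeta)$.
By \eqref{eq:info} we have $I(A';A,\xi,B,\zeta)=I(A;B,\zeta)\le2\delta L$.
Consequently
\begin{equation}\label{eq:info2}
  I(A;A')\le2\delta L,\qquad I(B;A,A',\xi)=I(B;A,A',\xi')\le5\delta L.
\end{equation}

Let $\alpha$ and $\alpha'$ be the last $d$ letters on the $q$-side of $A$ and $A'$, extended to left-infinite words by a fixed rule.
Let $u$ and $y$ be the first $d$ letters on the $q$-side and the $p$-side of $B$, respectively.
The pasts $\alpha,\alpha'$ determine two unstable arcs $\Gamma,\Gamma'$ crossing the rectangle $u_1$; we put $\Delta=0$ if they coincide.
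Compute $\zeta-\xi$ and $\zeta-\xi'$ from \eqref{eq:increment}, and subtract.
Terms beyond the first $d$ letters are negligible, and the $q$-side contributes $2^L$ times
\[
  \sum_{j=1}^{d}\big[\varphi^-(\alpha'u_1\dots u_j)-\varphi^-(\alpha u_1\dots u_j)\big].
\]
Since \eqref{eq:delta} may be evaluated with $\varphi^-$ in place of $\varphi$, we obtain
\begin{equation}\label{eq:W}
  \xi-\xi'=2^LW(B)+O(1),\qquad W(B)=\Delta(z_u)+w(A,A',u_1,y).
\end{equation}
Here $z_u$ is a chosen point of $\Gamma_u$, and $w$ is some function of the variables shown.

\step{Step 3: Iterating the resampling.}
Conditionally on $(A,A')$, construct a Markov sequence $\xi_0,(B_1,\xi_1),\dots,(B_M,\xi_M)$ as follows.
Let $\xi_0$ have the law of $\xi$.
For odd $i$, let $(B_i,\xi_i)$ have the law of $(B,\xi')$ given $\xi=\xi_{i-1}$.
For even $i$, let it have the law of $(B,\xi)$ given $\xi'=\xi_{i-1}$.

Each $(A,A',B_i)$ then has the law of $(A,A',B)$.
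Also $(A,A',\xi_M)$ has the law of $(A,A',\xi)$ or of $(A,A',\xi')$, so $H(\xi_M\mid A,A')\le F(n)$.
By \eqref{eq:W},
\begin{equation}\label{eq:V}
  F(n)\ge H([V]\mid A,A',\xi_0)-O(\log M),\qquad V=\sum_{i=1}^M(-1)^iW(B_i).
\end{equation}

Let $\PP$ denote the law of $(A,A',\xi_0,B_1,\dots,B_M)$.
Let $\PP_0$ be the law with the same marginal for $(A,A',\xi_0)$, under which the $B_i$ are independent copies of $B$, independent of $(A,A',\xi_0)$.
By the chain rule, the Markov property and \eqref{eq:info2}, the relative entropy satisfies
\begin{equation}\label{eq:KL}
  D(\PP\,\|\,\PP_0)\le\sum_{i=1}^MI(B_i;A,A',\xi_{i-1})\le5M\delta L.
\end{equation}

\step{Step 4: The summands fluctuate at most scales.}
We first show that, if $\delta$ is small,
\begin{equation}\label{eq:sep}
  \PP\big(\omega(u_1)\le2^{-\epsilon L}\big)\le2\epsilon.
\end{equation}
Let $\beta,\beta'$ be the last $d'=\lfloor c\epsilon L\rfloor$ letters of $\alpha,\alpha'$, with $c$ small.
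On the event in \eqref{eq:sep}, Lemma \ref{lem:geom}(1) shows that the strips of the rectangle $u_1$ defined by $\beta$ and $\beta'$ are equal or adjacent.
So $\beta'$ is one of boundedly many words determined by $\beta$.

Split a stationary word of length $d'$ into blocks of a fixed length, long enough that at least two blocks may follow each letter.
By Lemma \ref{lem:nonnull}, with probability close to one, half of these blocks have conditional probability bounded away from one given the preceding blocks.
By \eqref{eq:transport}, there is therefore $c_\epsilon>0$ such that, with probability at least $1-\epsilon$, the word $\beta'$ takes a value of probability at most $C2^{-c_\epsilon d'}$.
If $\beta$ and $\beta'$ were independent, then $\beta'$ would be such a value, and one of the words determined by $\beta$, with probability at most $C2^{-c_\epsilon d'}$.
The true probability of this event is thus at most $(I(A;A')+1)/(c_\epsilon d'-C)$.
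Together with \eqref{eq:info2}, this proves \eqref{eq:sep}.

For $\epsilon L\le j\le L$, let $d_j\le d/2$ be the least $r$ with $\omega(u_1\dots u_r)\le2^{-j}$.
Outside the event in \eqref{eq:sep}, Lemma \ref{lem:geom}(2) gives
\begin{equation}\label{eq:stop}
  c2^{-j}\le\omega(u_1\dots u_{d_j})\le2^{-j},
\end{equation}
so that $j\mapsto d_j$ is boundedly-to-one.

Let $b$ be as in Lemma \ref{lem:geom}.
Call $r$ \emph{free} if, under the law of $B$, each admissible word of length $b$ follows $u_1\dots u_r$ with probability at least $c_1$ given $(y,u_1,\dots,u_r)$.
These conditioning variables are known at time $q_0+r$.
By Lemma \ref{lem:nonnull}, we can choose $c_1=c_1(\epsilon)$ so that each $r\le d/2$ is free with probability at least $1-\epsilon$.

Say that $B$ is \emph{good at scale $j$} if $\omega(u_1)>2^{-\epsilon L}$ and $d_j$ is free.
The expected number of scales at which $B$ is not good is at most $C\epsilon L$, and the same holds for each $B_i$.
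Hence, for a uniformly random $j\in[\epsilon L,L]$, at least half of the $B_i$ are good at scale $j$ with probability at least $1-C\epsilon$.

\step{Step 5: The entropy of the sum.}
Let $\cG_j$ be generated by $A,A',\xi_0$ and, for each $B_i$, the corresponding variables $(y,u_1,\dots,u_{d_j})$.
These $\sigma$-algebras increase with $j$.
(Under $\PP_0$ a letter $u_1$ may be unable to follow $\alpha$ or $\alpha'$. We then put $d_j=1$; such atoms are $\PP$-null and play no role.)

Given $\cG_j$, the variables $W(B_i)$ are independent under $\PP_0$, and each ranges over an interval of length $2^{-j}$.
If $B_i$ is good, then \eqref{eq:stop} and Lemma \ref{lem:geom}(3) show that $W(B_i)$ has variance at least $c\,c_14^{-j}$.
Suppose that half of the $B_i$ are good.
By the Berry--Esseen theorem, the conditional distribution function of $V$ under $\PP_0$ is then within $O(M^{-1/2})$ of that of a Gaussian with standard deviation comparable to $2^{-j}\sqrt M$.
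The implied constants depend only on $\epsilon$.

We transfer this to $\PP$.
Put $m=\lceil\log M\rceil$, so that $\cG_{j+m}$ determines $V$ to within $2^{-j}$.
Consider the conditional laws of $\cG_{j+m}$ given $\cG_j$ under $\PP$ and under $\PP_0$.
By \eqref{eq:KL} and the chain rule, their expected relative entropies sum over $j\le L-m$ to at most $5mM\delta L$.
If $\delta$ is small, Pinsker's inequality shows that these laws are within $1/M$ in total variation, except with probability $\epsilon$ over $j$ and the atom of $\cG_j$.
So, with probability at least $1-C\epsilon$, the same Gaussian approximation holds under $\PP$.

Let $m'=\lfloor\frac14\log M\rfloor$, and partition $\R$ into dyadic intervals of length $2^{m'-j}$.
For fixed $K$, only $O(KM^{1/4})$ of them lie within $K$ standard deviations of the mean, and the probability of each is Gaussian up to $O(M^{-1/2})$.
The two discretised laws therefore approach each other in total variation as $M\to\infty$.
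Under the Gaussian law, neighbouring intervals in this range have asymptotically equal probabilities.
For large $M$ it follows that
\[
  H\big(\lfloor2^{j-m'}V\rfloor\;\big|\;\lfloor2^{j-m'-1}V\rfloor,\ \cG_j\big)\ge1-C\epsilon
\]
on average over $j$.
Summing over $j$ gives $H([V]\mid A,A',\xi_0)\ge(1-C\epsilon)L$ for large $L$.
In view of \eqref{eq:V}, the theorem is proved. \qed

\section{The entropy formula in the limit}\label{sec:entropy}

We now show that a spread clock identifies the limit measure.

\begin{theorem}\label{thm:entropy}
There is $f\in(0,1)$, which may be taken constant on a $C^1$-neighbourhood of $T$, with the following property.
Suppose that along a sequence of grids the law of the itinerary $a$ converges to $\nu$, and let $\mu$ be the projection of $\nu$ to $\T$.
Then $\mu=\srb$ provided that either
\begin{enumerate}
\item the forward clock is spread, or
\item the backward clock is spread, and there are $\vartheta>1-f$ and $C$ such that
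\begin{equation}\label{eq:weak}
  \sum_{i=0}^{n-1}\varphi^u\circ T^i\ge\vartheta\sum_{i=0}^{n-1}\varphi^s\circ T^i-C\qquad\text{for all }n.
\end{equation}
\end{enumerate}
\end{theorem}

We treat the two cases together, the second being the time reversal of the first.
We split the chain into two branches.
Steps 1 and 2 bound the information about the phase that is contained in their separation.
Step 3 recovers the phase from the separation and an itinerary, and Steps 4 and 5 compare the resulting entropies.

\subsection{Branching the chain}

In case (1) let $S=T$ and $n_i=q_i$.
In case (2) let $S=T^{-1}$ and $n_i=-p_{-i}$, and reverse the numbering of $Q_i$, $Y_i$ and $a_i$.
In this section $X$ and $\gamma$ refer to the unstable foliation of $S$.
Let $J_n$ be the unstable expansion of $S^n$ at $Y_0$, and let $2^\Lambda=\sup\|DS\|$.
By \eqref{eq:sinai},
\begin{equation}\label{eq:magnify}
  J_{n_0}=N2^{\tau_0+G},
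\end{equation}
where $G$ is a fixed H\"older function of the pair $(a,\sigma^{n_0}a)$.

In both cases $(Q_i)$ is a stationary Markov chain, given $N$.
Denote its matrix by $P$, and put
\[
  e=\E\log\frac{P(Q_0,Q_1)}{K_S(Q_0,Q_1)}.
\]
In case (1) we have $e=0$.
In case (2), if $\pi$ is the stationary vector, then
\[
  P(Q,Q')=\frac{\pi(Q')}{\pi(Q)}K_T(Q',Q),\qquad K_S(Q,Q')=2^{\psi(z)+O(1/N)}K_T(Q',Q)\quad(z\in Q').
\]
The terms $\log\pi$ cancel by stationarity, so $e\to-\int\psi\,d\mu$.
In both cases, therefore,
\begin{equation}\label{eq:chi}
  \lim_N\,(\E\log J_k-ke)=k\chi,\qquad\text{where }\chi=\int\varphi^u\,d\mu.
\end{equation}

Let $(Q_i')$ agree with $(Q_i)$ for $i\le0$ and evolve independently with matrix $P$ afterwards.
It has the same law as $(Q_i)$, and we mark the objects attached to it with a prime.
Let $z(Q)$ be the lower left corner of the cell $Q$.
Fix a small $\delta>0$ and then a large integer $k$, and put $L=\lceil\Lambda k\rceil$.
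Define
\[
  v_i=N\big(z(Q_i')-z(Q_i)\big)\in\Z^2,\qquad v=(v_1,\dots,v_k).
\]
We use the labelling $o_i=\lfloor\delta^{-1}N(Sz(Q_i)-z(Q_{i+1}))\rfloor$, with integer parts taken coordinatewise, and we put $\cD=x_{[-C_1L,C_1L]}$.
The data $\cD$ determine $Y_0,\dots,Y_k$, $Y_{n_0}$ and $G$ to within $2^{-C_2k}$, where $C_2$ can be made as large as we need by the choice of $C_1$.
Hats will denote such $\cD$-measurable approximations.
Finally, let
\[
  \ell=\max\big\{0,\lceil\log\hat J_k-\log(1+|v_k|)\rceil\big\}.
\]
This counts the binary scales that are lost before the branches separate.

\subsection{Proof of Theorem \ref{thm:entropy}}

Write $[\tau]=\lfloor2^L\tau_0\rfloor$.

\step{Step 1: A local model for the branch.}
For $U\in[0,1]^2$ and $|v_i|\le C2^{\Lambda k}$, Taylor's theorem gives
\[
  N\big(S(z(Q_i')+U/N)-z(Q_{i+1})\big)=\delta o_i+DS(\hat Y_i)(v_i+U)+O(\delta).
\]
Hence $K_S(Q_i',\cdot)$, regarded as a law for $v_{i+1}$, is within $C\delta$ of a law that depends only on $\cD$ and $v_i$.
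Add $C\delta$ to the latter law at each of the boundedly many nearby lattice points, and normalise.
This produces kernels $\tilde K_i(v_i,v_{i+1})$ that depend only on $\cD$, are within $C\delta$ of $K_S$ in total variation, and satisfy $K_S\le(1+C\delta)\tilde K_i$.

Let $\KK$ be the law of the path $v$ generated by these kernels from $v_0=0$.
Let $h_0=-\E\log P(Q_0,Q_1)$.
Since $(Q_i')$ is stationary,
\begin{equation}\label{eq:cross}
  -\E\log\KK(v)\le k(h_0+e+C\delta).
\end{equation}

\step{Step 2: The separation reveals little about the phase.}
We claim that there is $f\in(0,1)$ such that, for small $\delta$,
\begin{equation}\label{eq:escape}
  \KK(\ell\ge s)\le C2^{-fs}\qquad(s\ge0).
\end{equation}
Every path satisfies $v_{i+1}=DS(Y_i)v_i+O(1)$.
So its stable component is bounded, and $|v_i|\le C(1+|v_k|J_i/J_k)$.
If $\ell\ge s\ge1$, it follows that $|v_i|\le C_3$ for all $i\le\min(k,s/\Lambda)$.
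The corresponding cells then lie within $C_4/N$ of the orbit $(Y_i)$.

By hyperbolicity there is $k_0$ such that, within $k_0$ iterates, at least half of the area of any such cell moves further than $(C_4+2)/N$ from that orbit.
By Lemma \ref{lem:follow}, the $K_S$-chain leaves the region $|v_i|\le C_3$ within $k_0$ steps with probability at least some $c_0>0$.
For small $\delta$ the chain $\KK$ does so with probability at least $c_0/2$.
Iterating proves \eqref{eq:escape}.
The constants $\Lambda,C_3,C_4,k_0,c_0$, and hence $f$, depend only on bounds for $DT^{\pm1}$ and on the hyperbolicity constants.
They may therefore be chosen uniformly on a $C^1$-neighbourhood of $T$.

The variable $\ell$ takes $O(k)$ values and is determined by $(\cD,v)$.
Encode $v$ by giving $\ell$ and then using $\KK(\cdot\mid\ell)$.
By \eqref{eq:cross} and \eqref{eq:escape},
\[
  H(v\mid\cD)\le k(h_0+e+C\delta)-f\E\ell+O(\log k).
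\]
On the other hand, $v$ has entropy exactly $kh_0$ given $N$ and the whole chain $(Q_i)$, and these determine $\cD$ and $\tau_0$.
Therefore
\begin{equation}\label{eq:leak}
  I(v;[\tau]\mid\cD)\le ke-f\E\ell+C\delta k+O(\log k).
\end{equation}

\step{Step 3: Recovering the phase.}
Let $Z=(a'_j)_{n_0'\le j\le n_k'}$.
The two branches have the same past, so $Y_0'=\gamma_{Y_0}(s/N)$ for some $|s|\le C$.
By \ref{H4} and \eqref{eq:magnify},
\begin{equation}\label{eq:st}
  v_k=\pm J_ks\,X(Y_k)+O(1),\qquad Y'_{n_0}=\gamma_{Y_{n_0}}(t),\qquad |t|=2^{\tau_0+G}|s|.
\end{equation}
The first identity shows that $(\cD,v)$ determines $|s|$ to within $C/J_k$.

By bounded distortion, $n_0'-n_0$ is bounded, and the expansion along the second branch between times $n_0'$ and $n_k'$ is comparable to $J_k$.
So $Z$ and $n_0'-n_0$ place $Y'_{n_0}$ in a strip of bounded length and of width $O(1/J_k)$, transverse to the unstable leaves.
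The point $\gamma_{\hat Y_{n_0}}(t)$ is within $1/J_k$ of this strip.
Hence $(\cD,Z)$ confines $t$ to boundedly many intervals of length $C/J_k$.

When $|v_k|$ exceeds a suitable constant, $|s|$ and $|t|$ are comparable to $|v_k|/J_k$.
The last identity in \eqref{eq:st} then confines $\tau_0$ to boundedly many intervals of length $C/(1+|v_k|)$.
For the remaining values of $v_k$ the same is true because $\tau_0$ is bounded.
Thus
\begin{equation}\label{eq:recover}
  H([\tau]\mid\cD,v,Z)\le L-\E\log J_k+\E\ell+O(1).
\end{equation}

Now
\[
  H(Z\mid\cD,v)\ge I(Z;[\tau]\mid\cD,v)=H([\tau]\mid\cD)-I(v;[\tau]\mid\cD)-H([\tau]\mid\cD,v,Z).
\]
The clock is spread.
So \eqref{eq:chi}, \eqref{eq:leak} and \eqref{eq:recover} show that, for each large $k$, there are arbitrarily late terms of the sequence of grids for which
\begin{equation}\label{eq:main}
  H(Z\mid\cD,v)\ge k\chi-(1-f)\E\ell-C\delta k-o(k).
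\end{equation}
From now on we consider only these terms.

\step{Step 4: Few scales are lost.}
We claim that
\begin{equation}\label{eq:loss}
  \E\ell\le C\delta k+o(k).
\end{equation}
In case (1) this follows from \eqref{eq:leak}, because $e=0$ and mutual information is nonnegative.

In either case, every bounded function $\Phi$ on $\Sigma$ satisfies
\begin{equation}\label{eq:telescope}
  \E\sum_{n_0'<j\le n_k'}\Phi(\sigma^ja')=k\,\E\,\Phi(a),
\end{equation}
since the sums over $(0,n_0']$ and over $(k,n_k']$ have the same expectation.

Assume (2), and write $Z=Z_1Z_2$.
Here $Z_1$ is the shortest initial word along which $S$ expands by at least $2^\ell$, or is all of $Z$ if there is no such word.
By \eqref{eq:st} we have $|t|\le C2^{-\ell}$.
So $Z_1$ has boundedly many possible values given $(\cD,v)$.

For a word $w$, let $\Phi^u(w)$ be the sum of $\varphi^u$ along an orbit segment with itinerary $w$; it is defined up to $O(1)$.
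By \ref{H3}, the numbers $2^{-\Phi^u(w)}$ have bounded sum over the words of any given length.
Hence $H(Z_2)\le\E\,\Phi^u(Z_2)+O(\log k)$.
We have $\E\,\Phi^u(Z)=k\chi+O(1)$ by \eqref{eq:telescope}, and $\Phi^u(Z_1)\ge\vartheta\ell-C$ by \eqref{eq:weak}.
Therefore
\[
  H(Z\mid\cD,v)\le k\chi-\vartheta\E\ell+O(\log k).
\]
As $\vartheta>1-f$, comparison with \eqref{eq:main} gives \eqref{eq:loss}.

\step{Step 5: Pesin's formula.}
By \eqref{eq:main} and \eqref{eq:loss},
\[
  H(Z)\ge k(\chi-C\delta)-o(k).
\]
Fix $b\ge1$, and let $H_b$ be the entropy of $b$-blocks under $\nu$.
Let $p$ be the average of their $\nu$-law and the uniform law.
Encode $Z$ by giving its length, cutting it into $b$-blocks and coding each block with $p$.
Average over the $b$ possible positions of the cuts, and apply \eqref{eq:telescope} with $\Phi(a)=-\log p(a_1\dots a_b)$.
This gives
\[
  \limsup_NH(Z)\le k\,\frac{H_b+1}{b}+O_b(\log k).
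\]
Let $k\to\infty$, then $b\to\infty$, and then $\delta\to0$.
We obtain $h(\mu)=h(\nu)\ge\chi$, and so $\mu=\srb$ by \ref{H3}. \qed

\section{Convergence to the SRB measure}\label{sec:conv}

\subsection{Area-preserving maps}

Theorem \ref{thm:spread} says nothing when $\varphi^u$ and $\varphi^s$ are both trivial.
In that case $\psi$ is trivial, and there is a direct argument.

\begin{proposition}\label{prop:area}
If $\psi$ is trivial then $\mu_N\to\srb$.
\end{proposition}

\begin{proof}
By Liv\v{s}ic's theorem and conservation of total area, $\psi=g-g\circ T$ for a H\"older function $g$.
Then $\srb$ is proportional to $2^g\Leb$.
Let $\rho$ and $\tilde\rho$ be the densities of $\mu_N$ and $T_*\mu_N$.
Stationarity says that $\rho$ is the cellwise average of $\tilde\rho$.
Hence $\int\tilde\rho\log\rho=\int\rho\log\rho$, and a change of variables gives
\[
  \int\tilde\rho\log\frac{\tilde\rho}{\rho}=-\int\psi\rho=\int g\,(\tilde\rho-\rho)\le CN^{-c}.
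\]
By Pinsker's inequality, $\|T^n_*\mu_N-\mu_N\|_{TV}\le CnN^{-c/2}$ for all $n$.

The density $\rho$ is within $1/N$ in $L^1$ of a density with Lipschitz norm at most $N^C$.
By exponential mixing, $T^n_*\mu_N\to\srb$ if $n=\lceil C'\log N\rceil$ with $C'$ large.
These two facts prove the proposition.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thmB}]
Every sequence of integers $N\to\infty$ has a subsequence along which the law of the itinerary converges.
So it suffices to verify one of the hypotheses of Theorem \ref{thm:entropy} along such subsequences.
Under (2), the function $\varphi^u$ is not trivial by \ref{H3}, and the forward clock is spread by Theorem \ref{thm:spread}.

For (1), let $T_0$ be an Anosov diffeomorphism that preserves the smooth area $2^g\Leb$.
If $T$ is $C^1$-close to $T_0$, then $\psi+g\circ T-g$ is uniformly small.
So the Birkhoff sums of $\varphi^s-\varphi^u$ of length $n$ are at most $\epsilon n+C$, with $\epsilon$ as small as we please.
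Those of $\varphi^s$ are at least $cn-C$.
Both $c$ and the constant $f$ of Theorem \ref{thm:entropy} are uniform near $T_0$.
Hence \eqref{eq:weak} holds, with some $\vartheta>1-f$, on a $C^1$-neighbourhood of $T_0$.
Let $\mathcal U$ be the union of these neighbourhoods.

Let $T\in\mathcal U$.
If $\varphi^u$ is not trivial, we are in the case already treated.
If $\varphi^s$ is not trivial, the backward clock is spread by Theorem \ref{thm:spread}, and Theorem \ref{thm:entropy}(2) applies.
If both are trivial, Proposition \ref{prop:area} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
By Theorem \ref{thmB}, we may assume that $\varphi^u$ is cohomologous to a constant $\kappa$.
Since $-\varphi^u$ has pressure zero, $\kappa=\log|\lambda|$, where $\lambda$ is the expanding eigenvalue of the linear part of $T$.
As $\lambda$ is an algebraic unit, $\kappa$ is irrational.

For each $n$, let $N$ be uniformly distributed on the integers in $[\sqrt n,n]$.
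Every limit law of $\log N\bmod\kappa$, as $n\to\infty$, has bounded density.
Applying Proposition \ref{prop:random} and Theorem \ref{thm:entropy} along subsequences, we find that $\E\mu_N\to\srb$.

Any limit law of the random measure $\mu_N$ is thus carried by invariant measures and has barycentre $\srb$.
Since $\srb$ is ergodic, that law is a point mass.
So $\mu_N\to\srb$ in probability.
In other words, for each neighbourhood of $\srb$, the integers $N$ for which $\mu_N$ lies outside it have density zero.
A diagonal argument now gives convergence along a set of density one.

For dyadic grids take $N=2^j$, with $j$ uniformly distributed on the integers in $[\sqrt n,n]$.
Then $\log N\bmod\kappa$ becomes uniformly distributed because $\kappa$ is irrational, and the same argument applies.
\end{proof}

\begin{remark}
Condition \eqref{eq:weak} is used only in Step 4 of the proof of Theorem \ref{thm:entropy}, to show that two branches of the time-reversed chain separate.
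A proof of \eqref{eq:loss} without it would remove the exceptional set from Theorem \ref{thmA}.
\end{remark}

\appendix

\section{The proof of Lemma \ref{lem:geom}}\label{app}

We show that on a strip of width $r$ the temporal distance is a polynomial of bounded degree plus a term of size $r$ (Lemma \ref{lem:upper}), and that the second term is never negligible (Lemma \ref{lem:lower}).
Since $\Delta$ depends only on the cohomology class of $\varphi$, we may assume that $\varphi$ is $\varphi^u$ or $\varphi^u-\psi$.

\begin{lemma}\label{lem:jets}
For every $m\ge0$, the functions $X^m\varphi$ and $X^mJ$ are $C^1$ on $\T$.
\end{lemma}

\begin{proof}
Both $\varphi$ and $J$ are smooth functions of $(x,X(x))$.
So it suffices to treat $k_m=X^mk_0$, where $k_0$ is the curvature of the unstable leaves.
Differentiating the transformation rule for curvature $m$ times along $X$ gives
\[
  k_m\circ T=\beta_mk_m+g_m,\qquad \beta_m=\pm\frac{\det DT}{J^{3+m}},
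\]
where $g_m$ is a smooth function of $x,X,k_0,\dots,k_{m-1}$.
By induction, $g_m$ is $C^1$.
As $k_m$ is bounded,
\[
  k_m=\sum_{j\ge1}\Big(\prod_{i=1}^{j-1}\beta_m\circ T^{-i}\Big)\,g_m\circ T^{-j}.
\]
The product is comparable to $\|DT^j|_{E^s}\|\,\|DT^j|_{E^u}\|^{-2-m}$, evaluated at $T^{-j}x$.
Differentiating the $j$th term costs a factor of at most $Cj\|DT^j|_{E^s}\|^{-1}$.
Hence the series converges in $C^1$.
\end{proof}

Let $x'\in W^s_{\mathrm{loc}}(x)$ lie at stable distance $r\in(0,r_0]$ from $x$, where $r_0$ is small.
Put $x_t=\gamma_x(t)$, and let $x_t'$ be its stable projection to $W^u(x')$.
For $|t|\le1$, let $\Delta_{x,x'}(t)$ be the series \eqref{eq:delta} with $z=x_t$ and $z_0=x$.
By \ref{H4}, the restriction of $\Delta_{x,x'}$ to a short interval around $t_0$ agrees with $\Delta_{T^nx_{t_0},T^nx'_{t_0}}$, up to an additive constant and an affine change of variable.
We call this property \emph{rescaling}.

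Write $\Delta_{x,x'}=\Delta^++\Delta^-$, where $\Delta^+$ collects the terms with $j\ge0$.
The series $\eta^s=\sum_{j\ge0}d(\varphi\circ T^j)|_{E^s}$ defines a continuous $1$-form on $E^s$.
Let $f_z(t)$ be its value on the image of the unit stable vector at $z$ under the unstable holonomy from $z$ to $\gamma_z(t)$.
This is continuous in $(z,t)$, and
\begin{equation}\label{eq:plus}
  \Delta^+(t)=\int_x^{x'}\big(f_z(t_z)-f_z(0)\big)\,dz.
\end{equation}
Here the integral is along the stable leaf, and $\gamma_z(t_z)$ is the stable projection of $x_t$.
The maps $t\mapsto t_z$ are uniformly Lipschitz and tend to the identity as $r\to0$.
In particular, the functions $\Delta^+/r$ form a precompact subset of $C[-1,1]$.

\begin{lemma}\label{lem:upper}
There are $m$ and $C$ such that $\Delta^-=P+rw$, where $P$ is a polynomial of degree at most $m$, and $w$ is $C$-Lipschitz with $w(0)=0$.
\end{lemma}

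\begin{proof}
For $y\in W^u(x)$ put $\Psi(x,y)=\sum_{j\ge1}[\varphi(T^{-j}y)-\varphi(T^{-j}x)]$.
This is the integral from $x$ to $y$ of the form $\eta^u=\sum_{j\ge1}d(\varphi\circ T^{-j})|_{E^u}$, which is uniformly smooth along unstable leaves by \ref{H4}.

Let $\tilde x_t\in W^u(x')$ be at the same signed arclength from $x'$ as $x_t$ is from $x$.
Then
\[
  \Delta^-(t)=G_{x,x'}(t)+\Psi(\tilde x_t,x_t'),\qquad G_{x,x'}(t)=\Psi(x',\tilde x_t)-\Psi(x,x_t).
\]
The stable holonomy has derivative $\prod_{j\ge0}J(T^jx_t)/J(T^jx_t')=1+O(r)$.
So the arclength from $\tilde x_t$ to $x_t'$, and hence $\Psi(\tilde x_t,x_t')$, has Lipschitz norm $O(r)$.

Let $y_t\in W^u(Tx')$ be at the same signed arclength from $Tx'$ as $Tx_t$ is from $Tx$.
Since $\Psi(Tx,Ty)=\Psi(x,y)+\varphi(y)-\varphi(x)$, we have
\[
  G_{Tx,Tx'}(J(x)t)-G_{x,x'}(t)=\big[\varphi(\tilde x_t)-\varphi(x_t)-\varphi(x')+\varphi(x)\big]+\Psi(T\tilde x_t,y_t).
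\]
By Lemma \ref{lem:jets}, the bracket is $O(r)$ in $C^{m+1}$ on bounded intervals, for every $m$.
The same holds for the arclength from $T\tilde x_t$ to $y_t$, which is the difference of the integrals of $|J|$ over two nearby arcs of equal length.
So the whole right-hand side is $O(r)$ in $C^{m+1}$.

Apply this identity to the pairs $(T^{-j}x,T^{-j}x')$, whose distances are at most $2^{\Lambda j}r$, where now $2^\Lambda=\sup\|DT^{-1}\|$.
Stop at the first time $n$ at which the distance exceeds $r_0$, so that $2^{\Lambda n}r\ge r_0$.
The parameter $t$ is contracted by $C2^{-cj}$ after $j$ steps.
If $c(m+1)>\Lambda$, we obtain
\[
  \|G_{x,x'}^{(m+1)}\|_\infty\le C\sum_{j=1}^n2^{-c(m+1)j}\,2^{\Lambda j}r+C2^{-c(m+1)n}\le Cr.
\]
Take $P$ to be the Taylor polynomial of $G_{x,x'}$ at $0$.
\end{proof}

\begin{lemma}\label{lem:lower}
If $\varphi$ is not trivial and $r_0$ is small enough, then $\|\Delta_{x,x'}-P\|_\infty\ge cr$ for every polynomial $P$ of degree at most $m$.
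\end{lemma}

\begin{proof}
Suppose not.
Then there is a sequence of pairs $(x,x')$, with $r\to0$, for which $\Delta_{x,x'}$ is within $o(r)$ of such polynomials.
By rescaling, the pairs $(T^nx_{t_0},T^nx'_{t_0})$ have the same property, for each fixed large $n$ and $|t_0|\le\frac12$.
The iterates of an unstable arc become dense.
By a diagonal argument, we may therefore arrange that the base points converge to any prescribed $z\in\T$.

Divide by $r$, and pass to the limit using \eqref{eq:plus} and Lemma \ref{lem:upper}.
We find that $f_z$ is the sum of a polynomial of degree at most $m$ and a $C$-Lipschitz function that vanishes at $0$.
The functions $f_z$ are uniformly bounded on $[-1,1]$, so these polynomials are too.
Hence the $f_z$ are uniformly Lipschitz.
Now \eqref{eq:plus} gives $|\Delta^+(t)|\le C|t|$ for all pairs.
The same bound holds for $\Delta^-$, because $\eta^u$ is bounded.

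Let $\eta$ be the continuous $1$-form that equals $\eta^u$ on $E^u$ and $-\eta^s$ on $E^s$.
Then $T^*\eta-\eta=d\varphi$.
For a rectangle $R$ with stable and unstable sides, put $\Omega(R)=\oint_{\partial R}\eta$.
The set function $\Omega$ is additive and $T^2$-invariant, and it equals $\pm\Delta_{x,x'}(t)$ on the rectangle with corners $x,x_t,x_t',x'$.
So, for rectangles of bounded size, $|\Omega(R)|$ is at most a constant times the unstable length of $R$.

An even iterate of $T$ carries any Markov cylinder to a rectangle whose stable length is of order one.
By the Gibbs property, the unstable length of that rectangle is comparable to the SRB measure of the cylinder.
Thus $|\Omega|\le C\srb$ on cylinders, and $\Omega$ extends to a $T^2$-invariant signed measure with bounded density with respect to $\srb$.
By mixing, the density is constant.
The total mass is zero, because the boundary integrals over the Markov rectangles cancel.
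Hence $\Omega$ vanishes on cylinders and, by continuity, on all rectangles.

Integrating $\eta$ along stable and unstable arcs now defines a continuous function $G$ on $\R^2$, and $G\circ T-G-\varphi$ is constant for any lift of $T$.
The periods $G(x+n)-G(x)$ define a homomorphism $\Z^2\to\R$.
It is invariant under the linear part of $T$, which does not have the eigenvalue $1$, so it vanishes.
Thus $G$ descends to $\T$ and $\varphi$ is trivial, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:geom}]
By \eqref{eq:plus} and Lemma \ref{lem:upper}, we have $\Delta_{x,x'}=P+rw$, where $\deg P\le m$ and $w$ ranges over a precompact subset of $C[-1,1]$.
Put $\Theta=r+\osc_{[-1,1]}P$.
The functions $\Delta_{x,x'}/\Theta$ are then bounded and equicontinuous.

Let $I\subseteq[-1,1]$ be an interval of length at least $\epsilon$.
Rescaling by a number of iterates depending only on $\epsilon$, and applying Lemma \ref{lem:lower}, gives $\osc_I\Delta_{x,x'}\ge c_\epsilon r$.
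Equivalence of norms on polynomials gives $\osc_I\Delta_{x,x'}\ge c_\epsilon\osc_{[-1,1]}P-Cr$.
Combining the two,
\begin{equation}\label{eq:doubling}
  c_\epsilon\Theta\le\osc_I\Delta_{x,x'}\le C\Theta.
\end{equation}

Choose the Markov partition so fine that each rectangle has stable size at most $r_0$, and each unstable arc crossing it through a point $x$ lies in $\gamma_x([-1,1])$.
The map $T^{|u|-1}$ takes $\Gamma_u$ and $\Gamma'_u$ to two arcs crossing a rectangle.
The images of $\Gamma_u$ and $\Gamma_{ue}$ correspond to intervals of length bounded below.
So rescaling and \eqref{eq:doubling} give (2) and the first part of (1).
The second part of (1) is the H\"older continuity of $\Delta$.

For (3), choose $w$ and $w'$ so that $\Gamma_{uw}$ and $\Gamma_{uw'}$ contain points at which $\Delta|_{\Gamma_u}$ is maximal and minimal, respectively.
By equicontinuity and \eqref{eq:doubling}, the oscillation on each of these subarcs is at most $\omega(u)/4$ once $b$ is large.
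\end{proof}

\end{document}
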